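\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,url}
\newcommand{\tpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\em #1. ---} }
\newcommand{\epoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\thesubsection.} {\em #1.} }
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Griff}{\operatorname{Griff}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\btr}{b_{\mathrm{tr}}}
\newcommand{\nr}{\mathrm{nr}}

\begin{document}
\pagestyle{plain}
\title{Holomorphic $3$-forms and coniveau modulo $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n \geq 2$ there is a smooth projective complex fourfold $X$ with a non-zero holomorphic $3$-form such that all of $\rH^3(X,\Z/n)$ vanishes on a dense Zariski open subset. Thus the non-vanishing theorems of Bloch--Esnault and Farb--Kisin--Wolfson become false at every prime when their hypotheses on the reduction of $X$ are dropped. We also show that every smooth projective variety $Y$ is the base of a fibration $X \to Y$, with unirational general fiber, for which the $n$-torsion of $\Griff^2(X)$ attains the upper bound given by the Merkurjev--Suslin theorem.
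\end{abstract}
\maketitle

{\parskip=8pt

\section{Introduction}

A holomorphic form on a smooth projective variety prevents its rational cohomology from being supported on a divisor. Let $X$ be a smooth, connected, complex variety with function field $\C(X)$. For an abelian group $\Lambda$, put
$$\rH^i(\C(X),\Lambda) = \varinjlim_{V} \rH^i(V,\Lambda),$$
where $V$ runs over the dense Zariski opens of $X$ and the cohomology is singular cohomology. For $\Lambda=\Z/n$ this is the Galois cohomology of $\C(X)$. The kernel of the restriction map
\begin{equation}\label{restriction}
\rH^i(X,\Lambda) \to \rH^i(\C(X),\Lambda)
\end{equation}
is the first step $N^1\rH^i(X,\Lambda)$ of the coniveau filtration. If $X$ is projective and $\rH^0(X,\Omega^i) \neq 0$, then \eqref{restriction} is non-zero for $\Lambda = \Q$, by Hodge theory \cite{Grothendieck}.

Does the same hold for $\Lambda=\Z/p$? The difficulty is that an integral class can become divisible by $p$ on an open subset. The answer is yes for $i \leq 2$ (Remark \ref{lowdegree}). For $i \geq 3$, Bloch and Esnault proved it at primes of good ordinary reduction, under a mild further hypothesis \cite[Thm 1.2]{BE}. Farb, Kisin and Wolfson proved that if $X$ has unramified good reduction at $p$ and $p > i+2$, then the image of \eqref{restriction} has dimension at least $h^{i,0}(X)$ \cite[Thm 4]{FKW}. For a given $X$, this settles all but finitely many primes. It leaves open whether the condition on the reduction of $X$ is needed, even when $p$ is large compared to $i$. We show that it is needed at every prime, already in degree $3$.

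\tpoint{Theorem}\label{main}{\em For every integer $n \geq 2$ there is a smooth projective complex fourfold $X$ with $\rH^0(X,\Omega^3) \neq 0$ such that the restriction map
$$\rH^3(X,\Z/n) \to \rH^3(\C(X),\Z/n)$$
is zero. For fixed $n$, the number $h^{3,0}(X)$ can be made arbitrarily large.}

The variety has to depend on $n$, by the theorem of Farb, Kisin and Wolfson. Products with hypersurfaces give examples in higher degrees.

\tpoint{Corollary}\label{higher}{\em For every $n \geq 2$ and every $i \geq 5$ there is a smooth projective complex variety $X$ of dimension $i+1$ with $\rH^0(X,\Omega^i) \neq 0$ and $N^1\rH^i(X,\Z/n) = \rH^i(X,\Z/n)$.}

We do not treat $i=4$, and our construction does not produce threefolds.

For classes which lift to integral cohomology, the phenomenon can be produced over any base. Let $\Griff^2(X)$ denote the group of homologically trivial cycles of codimension $2$ modulo algebraic equivalence, and let
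$$\btr(X) = \dim_{\Q} \rH^3(X,\Q)/N^1\rH^3(X,\Q),$$
so that $\btr(X) \geq 2h^{3,0}(X)$. It is a consequence of the Merkurjev--Suslin theorem that the $n$-torsion subgroup $\Griff^2(X)[n]$ embeds in $(\Z/n)^{\btr(X)}$. See Proposition \ref{BOsequence}.

\tpoint{Theorem}\label{griffiths}{\em Let $Y$ be a smooth projective complex variety and let $n \geq 2$. There is a smooth projective variety $X$ and a surjective morphism $X \to Y$ with unirational general fiber such that
$$\rH^3(X,\Z) \to \rH^3(\C(X),\Z/n)$$
is zero. Moreover $\btr(X) = \btr(Y)$ and $\Griff^2(X)[n] \cong (\Z/n)^{\btr(Y)}$.}

Here is an outline of the proof of Theorem \ref{main}. The cohomology of an abelian variety $A$ is generated in degree $1$, and any class of degree $2$ with $\Z/n$ coefficients dies in the function field of a suitable Severi--Brauer scheme. So it is easy to kill $\rH^3(A,\Z/n)$. However, the total space then acquires new classes of degree $3$, which take the place of the old ones (Remark \ref{naive}). To prevent this, we work over $M = A \times B$, where $B$ approximates the classifying space of $(\Z/n)^r$. We choose quadratic expressions $\omega_1, \ldots, \omega_m$ in the classes of $\rH^1(M,\Z/n)$, and let $P \to M$ be the fiber product of the associated Severi--Brauer schemes. The new classes of degree $3$ on $P$ are measured by the kernel of
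$$\rH^1(M,\Z/n)^m \to \rH^4(M,\Z/n), \qquad (w_l) \mapsto \sum_l w_l \cup \beta(\omega_l),$$
where $\beta$ is the Bockstein (Proposition \ref{transgression}). There must be enough of the $\omega_l$ to generate all triple products, and few enough for this map to be injective. For random $\omega_l$ and large $r$, roughly $m > r^2/6$ suffices for the first condition and $m < r^2/3$ suffices for the second, so both can be met (Lemma \ref{random}). Then all of $\rH^3(P,\Z/n)$ dies at the generic point (Proposition \ref{construction}), while the holomorphic forms of $A$ survive on a compactification of $P$. Hyperplane sections bring the dimension down to $4$.

{\bf Relation to other work:} The non-vanishing of \eqref{restriction} in degree $3$ is the main input in the proofs by Schoen \cite{Schoen02}, Totaro \cite{Totaro16} and Scavia \cite{Scavia} that Chow groups modulo $p$ can be infinite. In \cite{FKW}, non-vanishing is used to bound essential dimension from below. For vanishing results in degree $3$ over finite fields, see Scavia and Suzuki \cite{SS}. Non-zero torsion in Griffiths groups was first found by Schoen \cite{Schoen92}. Schreieder \cite{Schreieder} (for $n=2$) and Alexandrou \cite{Alexandrou} (for all $n$) showed that the $n$-torsion can be infinite in codimension $3$. In codimension $2$ it is finite, and Theorem \ref{griffiths} shows that the known bound is attained for every $n$. Our two tools are classical. The approximation of classifying spaces by varieties goes back to Godeaux and Serre, and we use it in the form of \cite{Totaro99}. The method of imposing a space of quadratic relations through generic splitting fields, and then working in an exterior algebra, comes from the study of unramified cohomology by Saltman \cite{Saltman}, Bogomolov \cite{Bogomolov}, Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, and Peyre \cite{Peyre}. They use it to create unramified classes, whereas we use it to destroy them.

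\section{Severi--Brauer fibrations}\label{SBsection}

We construct the fibration $P$ and compute its cohomology in degree $3$.

Varieties are irreducible and defined over $\C$. We identify $\Z/n$ with $\mu_n$ using $\zeta = e^{2\pi i/n}$. The integral Bockstein $\rH^i(-,\Z/n) \to \rH^{i+1}(-,\Z)$ is denoted $\beta_{\Z}$, and its reduction modulo $n$ is denoted $\beta$. Recall that $\beta$ is a derivation.

Let $F$ be the function field of a variety. An element $f$ of $F^*$ is a map to $\C^*$ on some open set, so it has a class $(f) \in \rH^1(F,\Z)$. The group $\rH^i(F,\Z/n)$ is generated by the reductions of the products $(f_1) \cup \cdots \cup (f_i)$. This is Kummer theory for $i=1$, the Merkurjev--Suslin theorem for $i=2$ \cite{MS}, and the Rost--Voevodsky theorem in general \cite{Voevodsky}. In particular $\rH^i(F,\Z) \to \rH^i(F,\Z/n)$ is surjective. The long exact coefficient sequences then give two standard consequences (cf.\ \cite{BS}):
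\begin{equation}\label{torsionfree}
\rH^2(F,\Z) \text{ and } \rH^3(F,\Z) \text{ are torsion-free,}
\end{equation}
\begin{equation}\label{coefficients}
\Z/n \hookrightarrow \Z/4n \text{ induces an injection } \rH^3(F,\Z/n) \hookrightarrow \rH^3(F,\Z/4n).
\end{equation}

The Severi--Brauer schemes we need can be written down explicitly. Let $M$ be a smooth quasi-projective variety and let $e_1, \ldots, e_h$ be classes in $\rH^1(M,\Z/n)$, with $h \geq 1$. By the Riemann existence theorem, they define an \'etale torsor $\tilde M \to M$ under $G = (\Z/n)^h$. Given
$$\omega = \sum_{j<k} a_{jk}\, e_j \cup e_k, \qquad a_{jk} \in \Z/n,$$
define a bimultiplicative map $z : G \times G \to \mu_n$ by $z(g,g') = \zeta^{\sum_{j<k} a_{jk} g_j g'_k}$. Let $E$ be the vector space with basis $(\epsilon_g)_{g \in G}$, and put $\rho(g)\epsilon_{g'} = z(g,g')\epsilon_{g+g'}$. Then
\begin{equation}\label{projrep}
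\rho(g)\rho(g') = z(g,g')\rho(g+g'),
\end{equation}
so $G$ acts on $\proj(E)$. The quotient by the diagonal action
$$P_\omega = (\tilde M \times \proj(E))/G$$
is a smooth quasi-projective variety, and $\pi : P_\omega \to M$ is a bundle with fiber $\proj(E)$. The following proposition is standard. We include a proof in the appendix.

\tpoint{Proposition}\label{transgression}{\em There is an algebraic line bundle $L$ on $P_\omega$, of degree $\pm n$ on the fibers, such that $c_1(L) = \pi^*\omega$ in $\rH^2(P_\omega,\Z/n)$. In the integral Serre spectral sequence of $\pi$, one of the two generators of $\rH^2(\proj(E),\Z)$ transgresses to $\beta_{\Z}(\omega)$.}

Both theorems will be deduced from the next statement.

\tpoint{Proposition}\label{construction}{\em Let $U$ be a smooth quasi-projective variety and let $n$ be divisible by $4$. There is a smooth quasi-projective variety $P$ and a smooth surjective morphism $q : P \to U$ with unirational fibers, with the following properties.
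\begin{enumerate}
\item[(i)] For all $u,v,w$ in $\rH^1(U,\Z)$, the class $q^*(u \cup v \cup w)$ vanishes in $\rH^3(\C(P),\Z/n)$.
\item[(ii)] $\rH^3(P,\Z)$ and $q^*\rH^3(U,\Z)$ have the same image in $\rH^3(\C(P),\Z)$.
\item[(iii)] If $U$ is an abelian variety, then $\rH^3(P,\Z/n) \to \rH^3(\C(P),\Z/n)$ is zero.
\end{enumerate}}

We first fix notation, which stays in force through Section \ref{relations}. Let $B_0 = (\A^3 - \{0\})/\mu_n$, where $\mu_n$ acts by scalars. This is a smooth quasi-projective variety with the homotopy type of a $5$-dimensional lens space. Let $x \in \rH^1(B_0,\Z/n)$ be the class of the torsor $\A^3 - \{0\} \to B_0$, and let $c = \beta(x)$. Then $\rH^*(B_0,\Z/n)$ is a free $\Z/n$-module with basis
$$1,\ x,\ c,\ xc,\ c^2,\ xc^2,$$
and for each prime $p$ dividing $n$ these classes reduce to a basis of $\rH^*(B_0,\F_p)$. Up to sign, $c$ is the first Chern class of the algebraic line bundle associated to the torsor.

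Let $d$ be the rank of $\rH^1(U,\Z)$. For an integer $r$ to be chosen, put
$$B = B_0^r, \qquad M = U \times B, \qquad h = d+r.$$
Let $e_1, \ldots, e_d$ in $\rH^1(M,\Z/n)$ be the reductions of a basis of $\rH^1(U,\Z)$, and let $e_{d+1}, \ldots, e_h$ be the pullbacks of $x$ from the $r$ factors of $B$. Put $c_j = \beta(e_j)$, so that $c_j = 0$ for $j \leq d$. Let $H$ be the free $\Z/n$-module with basis $e_1, \ldots, e_h$. Elements of $H$ determine classes in $\rH^1(M,\Z/n)$. An element $\sum_{j<k} a_{jk} e_j \wedge e_k$ of $\bigwedge^2 H$ determines the class $\sum_{j<k} a_{jk} e_j \cup e_k$, which we denote by the same letter.

\begin{proof}[Proof of Proposition \ref{construction}]
By Proposition \ref{goodrelations} below, we can choose $r$ and $\omega_1, \ldots, \omega_m$ in $\bigwedge^2 H$ such that
\begin{equation}\label{generate}
\textstyle\sum_l H \wedge \omega_l = \bigwedge^3 H,
\end{equation}
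\begin{equation}\label{inject}
H^m \to \rH^4(M,\Z/n), \quad (w_l) \mapsto \textstyle\sum_l w_l \cup \beta(\omega_l) \quad \text{is injective.}
\end{equation}
Let $\pi : P \to M$ be the fiber product of the $P_{\omega_l}$ over $M$, and let $q$ be its composition with $M \to U$. Every fiber of $q$ is a quotient of $(\A^3 - \{0\})^r \times \proj(E)^m$, and is therefore unirational. Let $L_l$ be the pullback to $P$ of the line bundle on $P_{\omega_l}$ given by Proposition \ref{transgression}.

In $\rH^2(\C(P),\Z/n)$ we have $(f) \cup (f) = (f) \cup (-1) = 0$ for every $f$. So pullback and cup product define a ring homomorphism
$$\textstyle\bigwedge^* H \to \rH^*(\C(P),\Z/n).$$
It sends $\omega_l$ to the restriction of $c_1(L_l)$, which is zero because $L_l$ is trivial on a dense open set. By \eqref{generate}, it is zero on $\bigwedge^3 H$. This proves (i).

Now consider the Serre spectral sequence of $\pi$ with coefficients $\Lambda = \Z$ or $\Z/n$. The fiber $\proj(E)^m$ has no odd cohomology, and the monodromy on its cohomology is trivial. By Proposition \ref{transgression}, its second cohomology has a basis $t_1, \ldots, t_m$ such that $d_3(t_l)$ is the image of $\beta_{\Z}(\omega_l)$ in $\rH^3(M,\Lambda)$. We have $E_2 = E_3$, and the only terms of total degree $3$ are $E_3^{3,0} = \rH^3(M,\Lambda)$ and $E_3^{1,2} = \bigoplus_l \rH^1(M,\Lambda)\,t_l$. This gives an exact sequence
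\begin{equation}\label{serre}
\rH^3(M,\Lambda) \xrightarrow{\ \pi^*\ } \rH^3(P,\Lambda) \longrightarrow \bigoplus_l \rH^1(M,\Lambda)\,t_l \xrightarrow{\ d_3\ } \rH^4(M,\Lambda),
\end{equation}
in which $d_3(\sum w_l t_l) = -\sum w_l \cup \beta_{\Z}(\omega_l)$.

Take $\Lambda = \Z$, and note that $\rH^1(M,\Z) = \rH^1(U,\Z)$. If $d_3(\sum w_l t_l) = 0$, then reducing modulo $n$ and applying \eqref{inject} shows that $w_l = n w_l'$ for some $w_l'$ in $\rH^1(U,\Z)$. Since $c_1(L_l)$ restricts to $\pm n t_l$ on the fiber, the element $\sum w_l t_l$ is the image of $\sum \pm \pi^* w_l' \cup c_1(L_l)$. The latter class vanishes in $\rH^3(\C(P),\Z)$. Thus $\rH^3(P,\Z)$ and $\pi^*\rH^3(M,\Z)$ have the same image in $\rH^3(\C(P),\Z)$. Since $\rH^j(B,\Q) = 0$ for $1 \leq j \leq 3$, the group $\rH^3(M,\Z)$ is the direct sum of $\rH^3(U,\Z)$ and a torsion group. By \eqref{torsionfree}, the torsion group maps to zero in $\rH^3(\C(P),\Z)$. This proves (ii).

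Finally, let $U$ be an abelian variety and take $\Lambda = \Z/n$. Then $\rH^1(M,\Z/n) = H$, so $d_3$ is injective by \eqref{inject}, and $\pi^*$ is surjective by \eqref{serre}. By the K\"unneth formula, $\rH^3(M,\Z/n)$ is spanned by the classes $e_i \cup e_j \cup e_k$ and $c_j \cup e_k$. We saw above that the first kind vanish in $\rH^3(\C(P),\Z/n)$. The second kind vanish because $c_j$ is the first Chern class of an algebraic line bundle. This proves (iii).
\end{proof}

\epoint{Remark}\label{naive} The factor $B$ is what makes \eqref{inject} possible. Without it, $\omega$ would be an integral class and the transgression would vanish. The generator of $\rH^2(\proj(E),\Z)$ would then extend to a class $t$ on $P_\omega$ with $c_1(L) = \pi^*\omega \pm nt$. For $w$ in $\rH^1(U,\Z)$, the class $w \cup \omega$ would die modulo $n$ at the generic point, but only because it equals $\mp n$ times the new class $w \cup t$ there.

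\section{Choice of the quadratic relations}\label{relations}

We show that \eqref{generate} and \eqref{inject} can be satisfied simultaneously. The problem is one of linear algebra modulo each prime dividing $n$.

Let $V$ be a vector space of dimension $h = d + r$ over $\F_p$, with $r \geq 3$, and let $W$ be a subspace of dimension $d$. Write $\bar v$ for the image of $v \in V$ in $V/W$. Define
$$\Phi : V \otimes {\textstyle\bigwedge^2} V \to (V/W) \otimes \big({\textstyle\bigwedge^2} V/{\textstyle\bigwedge^2} W\big)$$
by
$$\Phi(w \otimes (u \wedge v)) = \bar u \otimes (w \wedge v) - \bar v \otimes (w \wedge u).$$

\tpoint{Lemma}\label{rank}{\em If $S \subseteq V$ is a subspace of dimension $s$, then the restriction of $\Phi$ to $S \otimes \bigwedge^2 V$ has rank at least $s(r-1)(r-2)/3$.}

\begin{proof}
Choose a basis $f_1, \ldots, f_h$ of $V$ which contains both a basis of $S$ and a basis of $W$. Let $I$ be the set of $i$ with $f_i \in S$, and let $J$ be the set of $j$ with $f_j \notin W$, so $|I| = s$ and $|J| = r$. The target of $\Phi$ has a basis consisting of the elements $\bar f_a \otimes (f_b \wedge f_c)$ with $a \in J$, $b < c$, and at least one of $b,c$ in $J$.

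For $i \in I$ and $j<k$ in $J - \{i\}$, consider the vector
$$\Phi(f_i \otimes (f_j \wedge f_k)) = \bar f_j \otimes (f_i \wedge f_k) - \bar f_k \otimes (f_i \wedge f_j).$$
There are at least $s\binom{r-1}{2}$ choices of $(i,j,k)$. Group them according to the set $\{i,j,k\}$. Vectors in different groups involve disjoint sets of basis elements. A group contains at most three vectors, one for each choice of $i$. Each of them involves exactly two basis elements, and different vectors in the group involve different pairs. Hence each is non-zero and any two are linearly independent. So the span of each group has dimension at least two thirds of its size, and the rank is at least $\frac{2}{3}s\binom{r-1}{2}$.
\end{proof}

\tpoint{Lemma}\label{random}{\em Suppose that
\begin{equation}\label{window}
\frac{h^2}{6} + h + 2 \ \leq\ m \ \leq\ \frac{(r-1)(r-2)}{3} - h - 2.
\end{equation}
Then there are $\omega_1, \ldots, \omega_m$ in $\bigwedge^2 V$ such that
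\begin{enumerate}
\item[(a)] $\sum_l V \wedge \omega_l = \bigwedge^3 V$;
\item[(b)] if $w_1, \ldots, w_m$ in $V$ satisfy $\Phi(\sum_l w_l \otimes \omega_l) = 0$, then all $w_l$ are zero.
\end{enumerate}}

\begin{proof}
Choose the $\omega_l$ independently and uniformly at random. We show that each of (a) and (b) fails with probability at most $1/3$.

If (a) fails, there is a non-zero linear form $\tau$ on $\bigwedge^3 V$ with $\tau(w \wedge \omega_l) = 0$ for all $w$ and $l$. Fix $\tau \neq 0$, let $K$ be the subspace of those $w$ for which the form $\tau(w \wedge -)$ on $\bigwedge^2 V$ is zero, and let $s \geq 1$ be the codimension of $K$. The forms $\tau(w \wedge -)$ make up a space of dimension $s$. So the probability that they all vanish on all the $\omega_l$ is $p^{-sm}$. The form $\tau$ factors through $\bigwedge^3(V/K)$, and there are at most $p^{sh}$ subspaces of codimension $s$. Hence the number of $\tau$ with a given $s$ is at most
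$$p^{sh + \binom{s}{3}} \leq p^{s(h + h^2/6)}.$$
By \eqref{window}, the probability that (a) fails is at most
$$\sum_{s \geq 1} p^{-2s} = \frac{1}{p^2-1} \leq \frac13.$$

For (b), fix a non-zero tuple $(w_l)$, and let $S$ be its span, of dimension $s \geq 1$. The map $(\omega_l) \mapsto \sum w_l \otimes \omega_l$ is a linear surjection onto $S \otimes \bigwedge^2 V$. By Lemma \ref{rank}, the probability that $\Phi(\sum w_l \otimes \omega_l) = 0$ is at most $p^{-s(r-1)(r-2)/3}$. The number of tuples whose span has dimension $s$ is at most $p^{sh}p^{sm}$. By \eqref{window}, the probability that (b) fails is again at most $\sum_{s \geq 1} p^{-2s} \leq 1/3$.
\end{proof}

We return to the notation of Section \ref{SBsection}, with $n$ divisible by $4$.

\tpoint{Proposition}\label{goodrelations}{\em For $r$ sufficiently large, there are $m$ and $\omega_1, \ldots, \omega_m$ in $\bigwedge^2 H$ satisfying \eqref{generate} and \eqref{inject}.}

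\begin{proof}
Since $d$ is fixed and $h = d+r$, the two bounds in \eqref{window} are asymptotic to $r^2/6$ and $r^2/3$. So for large $r$ there is an integer $m$ satisfying \eqref{window}. Note that $r$ and $m$ do not depend on $p$. For each prime $p$ dividing $n$, apply Lemma \ref{random} to $V = H/pH$, with $W$ the span of $e_1, \ldots, e_d$. By the Chinese remainder theorem, there are $\omega_1, \ldots, \omega_m$ in $\bigwedge^2 H$ whose reductions satisfy (a) and (b) for all these primes.

The quotient of $\bigwedge^3 H$ by $\sum H \wedge \omega_l$ is a finite $\Z/n$-module. By (a), it vanishes modulo every prime dividing $n$, so it is zero. This is \eqref{generate}.

For \eqref{inject}, let $\Gamma$ be a wedge of $d$ circles. Choose a map $\Gamma \to U$ under which the chosen basis of $\rH^1(U,\Z)$ pulls back to the standard basis of $\rH^1(\Gamma,\Z)$. It suffices to show that the composite
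$$\Psi : H^m \to \rH^4(M,\Z/n) \to \rH^4(\Gamma \times B,\Z/n)$$
is injective. By the K\"unneth formula, its target is a free $\Z/n$-module.

Fix a prime $p$ dividing $n$. In $\rH^*(\Gamma \times B,\F_p)$ we have $e_j \cup e_k = 0$ for $j,k \leq d$. We also have $e_j \cup e_j = 0$ for all $j$. For $p = 2$, this holds because $e_j$ lifts to a class with $\Z/4$ coefficients, so that $\mathrm{Sq}^1 e_j = 0$. Therefore $\bar e_i \otimes (e_j \wedge e_k) \mapsto c_i \cup e_j \cup e_k$ defines a linear map
$$\iota : (V/W) \otimes \big({\textstyle\bigwedge^2} V/{\textstyle\bigwedge^2} W\big) \to \rH^4(\Gamma \times B,\F_p).$$
It is injective, because the classes $c_i \cup e_j \cup e_k$ with $i>d$, $j<k$ and $k>d$ are distinct members of the K\"unneth basis. Since $\beta$ is a derivation,
$$w \cup \beta(e_j \cup e_k) = c_j \cup w \cup e_k - c_k \cup w \cup e_j.$$
So the reduction of $\Psi(w_1, \ldots, w_m)$ to $\F_p$ coefficients is $\iota\Phi(\sum w_l \otimes \omega_l)$. By (b), it is non-zero unless $(w_l)$ lies in $pH^m$.

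Suppose that $\Psi$ is not injective. Then its kernel contains an element of some prime order $p$, which has the form $(n/p)w$ with $w \in H^m - pH^m$. As the target of $\Psi$ is free, $(n/p)\Psi(w) = 0$ implies that $\Psi(w)$ is divisible by $p$. This contradicts the previous paragraph.
\end{proof}

\section{Vanishing at the generic point}

If $U$ is a dense open of a smooth projective variety $Y$, and $q : P \to U$ is as in Proposition \ref{construction}, then resolution of singularities gives a smooth projective variety $\overline P$ which contains $P$ as a dense open and to which $q$ extends as a morphism $\overline P \to Y$. This morphism is surjective. Its general fiber is birational to a fiber of $q$, and hence unirational.

\begin{proof}[Proof of Theorem \ref{main}]
Let $A$ be an abelian variety of dimension $g \geq 3$. Apply Proposition \ref{construction} to $U = A$ and the integer $4n$. The map $\rH^3(\overline P,\Z/4n) \to \rH^3(\C(P),\Z/4n)$ factors through $\rH^3(P,\Z/4n)$, so it is zero by (iii). By \eqref{coefficients}, the same holds with $\Z/n$ coefficients. Since $\rH^3(\overline P,\Z/n)$ is finite, it restricts to zero on a single dense open $V \subset \overline P$. Holomorphic forms pull back injectively along $\overline P \to A$, so $h^{3,0}(\overline P) \geq \binom{g}{3}$.

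The dimension of $\overline P$ is greater than $4$. Let $X \subset \overline P$ be a general complete intersection of very ample divisors, of dimension $4$. It is smooth and connected, and it meets $V$. By the Lefschetz hyperplane theorem, $\rH^3(\overline P,\Lambda) \to \rH^3(X,\Lambda)$ is an isomorphism for every $\Lambda$. Thus $h^{3,0}(X) \geq \binom{g}{3}$, and $\rH^3(X,\Z/n)$ restricts to zero on the dense open $X \cap V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{higher}]
Let $X_0$ be a fourfold as in Theorem \ref{main}, and let $Z \subset \proj^{i-2}$ be a smooth hypersurface of degree $i-1$. Then $Z$ has dimension $i-3$ and trivial canonical bundle, so $X = X_0 \times Z$ has a non-zero holomorphic $i$-form. The integral cohomology of $Z$ is torsion-free, whence
$$\rH^i(X,\Z/n) = \bigoplus_j \rH^{i-j}(X_0,\Z/n) \otimes \rH^j(Z,\Z/n).$$
In each summand, one of the two factors vanishes on a dense open. For $j = 0$ it is the first factor, and for $j > i-3$ it is the second, because an affine variety has no cohomology above its dimension. For $0<j<i-3$, the second factor is zero or is generated by a power of the hyperplane class. For $j = i-3$, the first factor vanishes on a dense open by the choice of $X_0$.
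\end{proof}

\epoint{Remark}\label{lowdegree} There are no such examples in degree $1$ or $2$. The map \eqref{restriction} is injective for $i=1$. For $i=2$ and $\Lambda=\Z/n$, its kernel is the image of the N\'eron--Severi group $\mathrm{NS}(X)$. So the image of \eqref{restriction} contains $(\rH^2(X,\Z)/\mathrm{NS}(X)) \otimes \Z/n$, which is non-zero when $h^{2,0}(X) \neq 0$.

\epoint{Remark} If $A$ is defined over $\overline{\Q}$, every step of the construction can be carried out over $\overline{\Q}$. So the fourfolds of Theorem \ref{main} may be taken to be defined over number fields. By \cite[Thm 4]{FKW}, they cannot have unramified good reduction at any prime $p > 5$ dividing $n$.

\section{Torsion in the Griffiths group}

For a smooth projective variety $X$, let $T(X)$ denote the image of $\rH^3(X,\Z)$ in $\rH^3(\C(X),\Z)$. By \eqref{torsionfree}, it is a free abelian group, and its rank is $\btr(X)$. We recall how it controls torsion cycles, following Bloch--Ogus \cite{BO} and Merkurjev--Suslin \cite[\S 18]{MS}.

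\tpoint{Proposition}\label{BOsequence}{\em $\Griff^2(X)[n] \cong \Ker\big(T(X)/n \to \rH^3(\C(X),\Z/n)\big)$.}

\begin{proof}
Let $\rH^3_{\nr}(X,\Z)$ be the kernel of the residue map
$$\rH^3(\C(X),\Z) \to \bigoplus_D \rH^2(\C(D),\Z),$$
where $D$ runs over the prime divisors of $X$. By \cite[Thm 4.2, Cor 7.4]{BO}, the coniveau spectral sequence gives an exact sequence
$$\rH^3(X,\Z) \to \rH^3_{\nr}(X,\Z) \to \CH^2(X)/\mathrm{alg} \to \rH^4(X,\Z).$$
Thus $\Griff^2(X) \cong \rH^3_{\nr}(X,\Z)/T(X)$. The groups $\rH^2(\C(D),\Z)$ are torsion-free by \eqref{torsionfree}, so any $y$ in $\rH^3(\C(X),\Z)$ with $ny \in T(X)$ lies in $\rH^3_{\nr}(X,\Z)$. Since $\rH^3(\C(X),\Z)$ is also torsion-free, $y \mapsto ny$ induces an isomorphism
$$\Griff^2(X)[n] \cong \big(T(X) \cap n\rH^3(\C(X),\Z)\big)/nT(X).$$
By the coefficient sequence, $n\rH^3(\C(X),\Z)$ is the kernel of reduction to $\rH^3(\C(X),\Z/n)$.
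\end{proof}

\begin{proof}[Proof of Theorem \ref{griffiths}]
If $\dim Y < 3$, then $\rH^3(\C(Y),\Lambda) = 0$ for all $\Lambda$ and we can take $X=Y$. So assume $\dim Y \geq 3$, and put $F = \C(Y)$. Let $T' \subset \rH^3(F,\Z)$ be the group of classes having a non-zero multiple in $T(Y)$, together with $0$. It is torsion-free of finite rank $\btr(Y)$, so $T'/4nT'$ is finite. Hence the image of $T'$ in $\rH^3(F,\Z/4n)$ is finite. By the Rost--Voevodsky theorem, this image is contained in the subgroup generated by finitely many products $(f_1) \cup (f_2) \cup (f_3)$. Choose a dense open $U \subset Y$ on which all the functions involved are regular and invertible. Apply Proposition \ref{construction} to $U$ and $4n$. Let $X = \overline P$, and let $q : X \to Y$ denote the extended morphism. By (i),
\begin{equation}\label{Tdies}
q^*T' \text{ maps to zero in } \rH^3(\C(X),\Z/n).
\end{equation}

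We claim that if $\eta \in \rH^3(X,\Z)$ and $\eta_0 \in \rH^3(F,\Z)$ satisfy $\eta = q^*\eta_0$ in $\rH^3(\C(X),\Z)$, then $\eta_0 \in T'$, and that $\eta_0 = 0$ if $\eta = 0$. Choose a dense open $U' \subset Y$ on which $\eta_0$ is defined, and a dense open $V \subset q^{-1}(U')$ on which $\eta = q^*\eta_0$. Let $Y' \subset X$ be a general complete intersection of very ample divisors with $\dim Y' = \dim Y$. It is smooth and connected, it meets $V$, and the restriction $q' : Y' \to Y$ is generically finite, of some degree $\delta \geq 1$. The image of $Y' - V$ is a proper closed subset of $Y$. So after shrinking $U'$, we may assume that $q'$ is finite \'etale over $U'$ and that $q'^{-1}(U') \subset V$. The Gysin image $q'_*(\eta|_{Y'})$ in $\rH^3(Y,\Z)$ then restricts on $U'$ to
$$q'_* q'^* \eta_0 = \delta\eta_0.$$
Thus $\delta\eta_0 \in T(Y)$. If $\eta = 0$, then $\delta\eta_0 = 0$, and $\eta_0 = 0$ by \eqref{torsionfree}. This proves the claim.

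By the claim, $q^*$ is injective on $\rH^3(F,\Z)$. By the claim and (ii),
$$q^*T(Y) \subseteq T(X) \subseteq q^*T'.$$
Comparing ranks gives $\btr(X) = \btr(Y)$. By \eqref{Tdies}, the map $T(X) \to \rH^3(\C(X),\Z/n)$ is zero. Proposition \ref{BOsequence} now gives
$$\Griff^2(X)[n] \cong T(X)/n \cong (\Z/n)^{\btr(Y)}. \qedhere$$
\end{proof}

\epoint{Example} Let $Y \subset \proj^4$ be a very general quintic threefold. The monodromy representation on $\rH^3(Y,\Q)$ is irreducible and $h^{3,0}(Y) = 1$, so $N^1\rH^3(Y,\Q) = 0$ and $\btr(Y) = 204$. A fibration of smooth projective varieties with rationally connected general fiber induces an isomorphism on fundamental groups \cite[Thm 5.2]{Kollar}. So for every $n$, Theorem \ref{griffiths} gives a simply connected smooth projective variety $X$ with $\Griff^2(X)[n] \cong (\Z/n)^{204}$.

\appendix
\section{Transgression in a Severi--Brauer scheme}

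We prove Proposition \ref{transgression}, keeping the notation which precedes it.

The operators $\rho(g)$ act on the tautological line bundle $\mathcal{O}(-1)$ of $\proj(E)$. Since $z^n = 1$, equation \eqref{projrep} shows that they define an action of $G$ on $\mathcal{O}(-n)$. This line bundle therefore descends from $\tilde M \times \proj(E)$ to an algebraic line bundle $L_0$ on $P_\omega$, of degree $-n$ on the fibers.

To compute $c_1(L_0)$ modulo $n$, cover $M$ by open sets $M_a$, in the classical topology, over which $\tilde M$ is trivial. Let $g_{ab}$ be the locally constant $G$-valued transition functions. The $j$th coordinate of $(g_{ab})$ is a \v{C}ech cocycle representing $e_j$. By the formula for cup products of \v{C}ech cocycles, $z(g_{ab},g_{bc})$ represents $\omega$. Over $M_a$ we have $P_\omega \cong M_a \times \proj(E)$, and the maps $\rho(g_{ab})$ identify the bundles $\mathcal{O}(-1)$ over the overlaps. Pass to a refinement of the cover of $P_\omega$ on which these bundles are trivial. The identifications are then given by invertible holomorphic functions $u_{ab}$. By \eqref{projrep}, the coboundary of $(u_{ab})$ is $z(g_{ab},g_{bc})$, and by construction the $u_{ab}^n$ are transition functions for $L_0$. So the boundary map of the Kummer sequence
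$$1 \to \mu_n \to \mathcal{O}^* \xrightarrow{\ n\ } \mathcal{O}^* \to 1$$
takes the class of $L_0$ to $\pm\pi^*\omega$. Comparison with the exponential sequence shows that this boundary map is $c_1$ modulo $n$. Thus $L_0$ or its dual is a line bundle $L$ with the required properties.

For the second assertion we use normalized singular cochains. Let $\tilde\omega$ be an integral cochain on $M$ lifting a cocycle which represents $\omega$. Then $d\tilde\omega = nb$, where $b$ is a cocycle representing $\beta_{\Z}(\omega)$. Let $\gamma$ be an integral cocycle representing $c_1(L)$. Modulo $n$, the cochain $\pi^*\tilde\omega - \gamma$ is a coboundary. After changing $\gamma$ by an integral coboundary, we may therefore write
$$\pi^*\tilde\omega - \gamma = n\tilde t$$
for an integral cochain $\tilde t$. Applying $d$ gives $d\tilde t = \pi^* b$. The cochain $\pi^*\tilde\omega$ restricts to zero on a fiber, so $\tilde t$ restricts there to the cocycle $-\gamma/n$. Since $L$ has degree $\pm n$, this cocycle represents a generator of $\rH^2(\proj(E),\Z)$. By the definition of transgression, that generator transgresses to the class of $b$. \qed

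}

\end{document}
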